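\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[vmargin=3.2cm,hmargin=2.4cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem*{convention}{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}

\title{\textbf{Almost Quadratic Growth of Reeb Orbits\\ on Starshaped Hypersurfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

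\maketitle

\begin{abstract}
Let $Q$ be a closed manifold of dimension at least two with infinite abelian fundamental group, and $\Sigma\subseteq T^*Q$ any starshaped hypersurface. We prove that the number of geometrically distinct Reeb orbits on $\Sigma$ of period at most $T$ is at least $cT^2/\log T$ for all large $T$, and at least $cT^2$ for arbitrarily large $T$. Neither a circle action nor non-degeneracy is needed. The same bounds hold for infinite virtually solvable or linear fundamental groups, and for all manifolds with a non-trivial $S^1$-action that are not rationally aspherical.
\end{abstract}

\section{Introduction}

Bangert and Hingston \cite{BH} proved in 1984 that a closed Riemannian manifold $Q$ with $\pi_1(Q)\cong\Z$ and $\dim Q\geq 2$ carries at least $cT/\log T$ geometrically distinct closed geodesics of length at most $T$, for some $c>0$ and all large $T$. Closed geodesics are the closed Reeb orbits of the unit sphere bundle in $T^*Q$. The same counting problem therefore makes sense on any fibrewise \textbf{starshaped} hypersurface $\Sigma\subseteq T^*Q$. We write $\cN_\Sigma(T)$ for the number, possibly infinite, of geometrically distinct closed Reeb orbits on $\Sigma$ of period at most $T$.

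If $\pi_1(Q)$ has exponentially many conjugacy classes, then $\cN_\Sigma$ grows exponentially \cite{Hei}. If the Betti numbers of the free loop space are asymptotically unbounded, then there are infinitely many orbits \cite{McL,HM}. The first growth estimate in the spirit of \cite{BH} is due to Pellegrini \cite{Pel}. Call an $S^1$-action on $Q$ \textbf{non-trivial} if its orbits have infinite order in $H_1(Q;\Z)$. Pellegrini showed that such an action forces $\cN_\Sigma(T)\geq c\log T$ for non-degenerate $\Sigma$. Fernandes and Pering \cite{FP} improved this to
$$\liminf_{T\to\infty}\cN_\Sigma(T)\cdot\frac{\log T}{T}>0$$
for all $\Sigma$. In place of the action they only need a loop homology class that is non-nilpotent for the Chas--Sullivan product and lies over a non-torsion element of $H_1(Q;\Z)$. Both theorems thus carry a topological hypothesis that is absent from \cite{BH}.

We extend the theorem of Bangert and Hingston to all starshaped hypersurfaces, and gain a factor of $T$ over the bounds of \cite{BH,FP}. A finitely generated group has \textbf{at least linear conjugacy growth} if, for some $c>0$ and all $j$, its ball of radius $j$ meets at least $cj$ conjugacy classes.

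\begin{maintheorem}[Main Theorem]
Let $Q$ be a closed connected manifold of dimension $n\geq2$ satisfying one of the following conditions:
\begin{enumerate}[(a)]
\item $\pi_1(Q)$ is infinite, and it is virtually solvable or linear;
\item $Q$ admits a non-trivial $S^1$-action and $\pi_k(Q)\otimes\Q\neq0$ for some $k\geq2$;
\item $\pi_1(Q)$ has a finite index subgroup $\Z\times K$, where $K$ has at least linear conjugacy growth.
\end{enumerate}
Then every starshaped hypersurface $\Sigma\subseteq T^*Q$ satisfies
\begin{equation}\label{eq main}
\liminf_{T\to\infty}\cN_\Sigma(T)\cdot\frac{\log T}{T^2}>0
\qquad\text{and}\qquad
\limsup_{T\to\infty}\frac{\cN_\Sigma(T)}{T^2}>0.
\end{equation}
\end{maintheorem}

The essential case of (a) is $\pi_1(Q)\cong\Z$; the other groups are handled by finite covers and known counts of conjugacy classes. For $\pi_1(Q)\cong\Z$ the estimate \eqref{eq main} appears to be new even for Riemannian metrics. For general $\Sigma$ we know of no earlier proof that there are infinitely many orbits over every such $Q$. Theorem \ref{theorem criteria} gives further sufficient conditions, and Corollary \ref{corollary rf} gives infinitely many orbits whenever $\pi_1(Q)$ is infinite and residually finite.

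Here is an outline of the proof. Let $\eta\in\pi_1(Q)$ have infinite order in $H_1(Q;\Z)$, and let $\cL_m$ be the component of the free loop space belonging to $\eta^m$. The arguments of \cite{BH,Pel,FP} look for one new orbit in $\cL_m$. We show that $\cL_m$ contains at least $cm$ orbits of period at most $Cm$. If $m$ is prime, only boundedly many of them are iterates of high order, and summing over the primes gives $T^2/\log T$.

The orbits are critical points of a finite-dimensional action function, obtained by the method of \textbf{broken trajectories} of Chaperon \cite{Cha} and Laudenbach--Sikorav \cite{LS}. A single degenerate orbit can carry arbitrarily much homology, so Betti numbers do not count orbits. We use two other estimates.

The first is a Lusternik--Schnirelmann estimate. The action is unbounded below, so we need cup products, and $\cL_m$ may have very few of them. We therefore take the products in an auxiliary space $W\to\cL_m$, using classes that vanish on the homotopy fibre. Such classes are supplied by the mapping theorem of F\'elix and Halperin \cite{FH}; compare the work of Fadell and Husseini \cite{FaH} on the category of free loop spaces, and the use of fibrations in Morse theory in \cite{BDHO}. This proves (b). It also settles $\pi_1(Q)\cong\Z$ when the universal cover $X$ has infinite-dimensional rational homology.

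In the remaining case every $\cL_m$ with $m\geq 1$ may have the rational homology of a circle. We then count the degrees in which a cover of $\cL_m$ has homology modulo a prime $p$. As in Gromoll--Meyer \cite{GM}, one orbit accounts for boundedly many degrees. For $m$ divisible by a fixed integer, this cover has the same $\F_p$-homology as the free loop space of $X$. The latter is non-zero along an arithmetic progression of degrees by an argument of Sullivan \cite{VS}. A version of Gromov's length estimate \cite{Gro}, uniform in $m$, bounds the periods.

\begin{remark}\label{remark sharp}
Under (b) the proof produces, for every $\Sigma$, at least $cT^2$ different pairs (free homotopy class, period) with period at most $T$. For this count the order $T^2$ is optimal. Indeed, on a product $S^1\times S^{n-1}$ of round spheres of circumference one with $n\geq3$, the closed geodesics in the class $m$ have the lengths $\sqrt{m^2+j^2}$, $j\in\Z$. They come in continuous families, so this example gives no upper bound for $\cN_\Sigma$ itself. For quadratic growth of three-dimensional Reeb flows see \cite{Alb,HLW}.
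\end{remark}

\begin{remark}\label{remark open}
The statement one would like is $\liminf\cN_\Sigma(T)/T^2>0$ for every $Q$ with non-zero first Betti number and $n\geq 2$. We fall short of it in two ways. First, we remove the logarithm only along a sequence of $T$. Second, some fundamental groups are not covered; in this generality even the existence of infinitely many closed geodesics seems to be open, see the discussion in \cite{DX}. Among the manifolds considered in \cite{Pel} the possible exceptions are very special. A non-trivial $S^1$-action gives a finite index subgroup $\Z\times K$ of $\pi_1(Q)$. The Main Theorem therefore applies unless $Q$ is rationally aspherical and $K$ is an infinite finitely presented group that fails to have at least linear conjugacy growth. We know of no such group. For such a manifold we would not improve on \cite{FP}.
\end{remark}

\section{Reeb Orbits and Broken Trajectories}\label{section broken}

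\subsection{Preliminaries}

Let $Q$ be a closed connected $n$-manifold, $\cL Q$ its space of continuous loops $\R/\Z\to Q$, and $\lambda=p\,dq$ the Liouville form. Hamilton's equations are $\dot q=\partial_pH$, $\dot p=-\partial_qH$. A hypersurface is starshaped if it has the form $\Sigma=h^{-1}(1)$, where $h\colon T^*Q\to[0,\infty)$ is fibrewise positively homogeneous of degree one, and is smooth and positive off the zero section. The Hamiltonian flow of $h$ restricts on $\Sigma$ to the Reeb flow of $\lambda|_\Sigma$.

A \textbf{closed orbit} is a periodic Reeb trajectory, up to time shift, together with one of its positive periods. It is \textbf{simple} if that period is minimal. Thus iterates count as different closed orbits, while $\cN_\Sigma$ counts the simple ones. We say that a closed orbit lies in a component of $\cL Q$ if its projection to $Q$ does.

\begin{convention}
Given $\Sigma$, we fix a Riemannian metric on $Q$, scaled so that $|p|\leq h(q,p)$. We let $\delta$ be half the injectivity radius and put $v(q,q')=\exp_q^{-1}(q')$ for $d(q,q')<\delta$.
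\end{convention}

For the rest of this section fix $\ell>0$ and a component $\cL\subseteq\cL Q$ of non-contractible loops. We assume:
\begin{equation}\label{eq finite}
\text{the closed orbits in $\cL$ have only finitely many periods in $(0,2\ell]$.}
\end{equation}
Choose $\ell<a'<a<2\ell$ such that $a$ is not one of these periods. Choose a smooth function $f$ with $f=0$ on $(-\infty,1]$, $f''>0$ on $(1,2)$ and $f'=a$ on $[2,\infty)$. Let $\varphi^s$ be the flow of $H=f\circ h$.

On the level $\{h=r\}$ this flow is a copy of the Reeb flow run at speed $f'(r)$. Hence the fixed points of $\varphi^1$ whose trajectory lies in $\cL$ form one circle for each closed orbit in $\cL$ of period $T<a$. That circle lies on the level $r\in(1,2)$ with $f'(r)=T$. Its action is $rf'(r)-f(r)$, which is positive and depends only on $T$.

\subsection{The Discrete Action}

Let $N$ be a large even integer and $\tau=1/N$. The base component of $X_H$ is bounded. We may therefore assume that trajectories of duration $\tau$ project to curves of length at most $\delta/2$, and that $\tau\ell\leq\delta/2$. For $z=(q,y)\in T^*Q$ write $\varphi^\tau(z)=(q',y')$ and $v=v(q,q')$, and define
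$$\psi(z)=\big(q,\;y'\circ d_v\exp_q\big)\in T^*_qQ,\qquad
\sigma(z)=\int_0^\tau\big(\lambda(X_H)-H\big)(\varphi^s(z))\,ds.$$
By Cartan's formula $d\sigma=y'\,dq'-y\,dq$. The integrand equals $hf'(h)-f(h)$, so $\sigma$ is bounded.

\begin{lemma}\label{lemma generating}
For large $N$ the map $\psi$ is a diffeomorphism of $T^*Q$, and there is a smooth function $S\colon T^*Q\to\R$ such that
$$G(q,q',p)=\langle p,v(q,q')\rangle-S(q,p),\qquad p\in T_q^*Q,$$
has the following properties.
\begin{enumerate}[(i)]
\item If $z=(q,y)$, $\varphi^\tau(z)=(q',y')$ and $\psi(z)=(q,p)$, then at the point $(q,q',p)$ we have
$$G=\sigma(z),\qquad\partial_pG=0,\qquad\partial_qG=-y,\qquad\partial_{q'}G=y'.$$
\item $S$ vanishes on the zero section, and $S(q,p)\geq\tau a'|p|-C_0$ for some constant $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\psi$ preserves the fibres and is homogeneous of degree one on $\{h\geq2\}$. As $\tau\to0$ it tends to the identity in $C^1$ on compact sets. Its fibre derivative is therefore uniformly close to the identity for large $N$, and $\psi$ is a diffeomorphism.

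Define $S$ by $S(\psi(z))=\langle p,v\rangle-\sigma(z)$. Then $G=\sigma(z)$ at the points in (i), and $\partial_{q'}G=y'$ there by the definition of $p$. Differentiating the identity $G=\sigma(z)$ with respect to $z$ gives, in cotangent coordinates,
$$\partial_qG\,dq+\partial_pG\,dp=-y\,dq.$$
Since $(q,p)$ are coordinates for $z$, this proves (i).

On the zero section $v=0$ and $\sigma=0$. On $\{h\geq2\}$ homogeneity gives the uniform estimates $v=\tau a\,\partial_ph(z)+O(\tau^2)$ and $p=y+O(\tau|y|)$. By Euler's identity,
$$\langle p,v\rangle=\tau a\,h(z)+O(\tau^2|y|)\geq\tau a'|p|$$
for small $\tau$. As $\sigma$ is bounded and $\{h\leq2\}$ is compact, (ii) follows.
\end{proof}

Let $B\subseteq Q^N$ be the open set of all $(q_i)_{i\in\Z/N}$ with $d(q_i,q_{i+1})<\delta$ whose broken geodesic loop lies in $\cL$. Let $\iota\colon B\to\cL$ be the map to that loop. Let $E\to B$ be the vector bundle with fibre $\bigoplus_iT^*_{q_i}Q$. Parallel transport identifies $E$ with a sum of $N$ copies of one bundle. Since $N$ is even, $E$ is orientable. The \textbf{discrete action} is
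$$\cA\colon E\to\R,\qquad\cA(q,p)=\sum_{i\in\Z/N}G(q_i,q_{i+1},p_i).$$
To a point of $E$ we associate the points $z_i=\psi^{-1}(q_i,p_i)\in T^*Q$.

\begin{proposition}\label{proposition action}
\begin{enumerate}[(i)]
\item The map $z_0\colon E\to T^*Q$ identifies the critical points of $\cA$ with the fixed points of $\varphi^1$ whose trajectory lies in $\cL$. A critical value is positive and depends only on the period of the corresponding closed orbit.
\item Along the critical circle of a closed orbit, the Morse index and the nullity of $\cA$ are constant, and the nullity is at most $2n$.
\item $E$ has a complete Riemannian metric for which every sequence with $\Vert d\cA\Vert\to0$ has a convergent subsequence.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $z_i=(q_i,y_i)$ and $\varphi^\tau(z_i)=(q_i',y_i')$. We compare the derivatives of $G$ at $(q_i,q_{i+1},p_i)$ with those at $(q_i,q_i',p_i)$, which are given by Lemma \ref{lemma generating}. The terms involving $S$ cancel in the differences. Thus
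\begin{equation}\label{eq dp}
\partial_{p_i}\cA=v(q_i,q_{i+1})-v(q_i,q_i').
\end{equation}
When each $q_j'$ is close to $q_{j+1}$, we also get in local coordinates
\begin{equation}\label{eq dq}
\partial_{q_i}\cA=y_{i-1}'-y_i+O\Big(|p|\cdot\max_jd(q_j',q_{j+1})\Big).
\end{equation}
So $d\cA=0$ if and only if $z_{i+1}=\varphi^\tau(z_i)$ for all $i$. In that case $\cA=\sum_i\sigma(z_i)$ is the action of the trajectory. This proves (i).

Linearising \eqref{eq dp} and \eqref{eq dq} at a critical point shows that the kernel of the Hessian consists of the variations $(\zeta_i)$ of $(z_i)$ with $\zeta_{i+1}=d\varphi^\tau(\zeta_i)$. It is isomorphic to $\ker(d\varphi^1(z_0)-\mathrm{id})$. The dimension of this space is at most $2n$ and is constant along a trajectory. A continuous family of quadratic forms with constant nullity has constant index, which proves (ii).

For (iii), use a metric connection to split $TE$. On the horizontal part take a complete metric of $B$. On the vertical part take the fibre metric divided by $1+|p|^2$. The resulting metric is complete, because the projection to $B$ and the function $\operatorname{arsinh}|p|$ are $1$-Lipschitz.

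Consider a sequence with $\Vert d\cA\Vert\to0$. Then $(1+|p|)\,|\partial_p\cA|\to0$, so by \eqref{eq dp}
$$(1+|p|)\,d(q_i',q_{i+1})\to0\qquad\text{for all }i.$$
Since $d(q_i,q'_i)\leq\delta/2$, after passing to a subsequence the base points converge in $B$. In coordinates near the limit, $\partial_q\cA$ differs from the horizontal derivative by $O(|p|\,|\partial_p\cA|)$. Hence $\partial_q\cA\to0$, and \eqref{eq dq} gives $y'_{i-1}-y_i\to0$. As the flow preserves $h$, it follows that $h(z_{i+1})-h(z_i)\to0$.

Suppose that $p$ is unbounded. Then all $h(z_i)$ tend to infinity along a subsequence. Divide all $z_i$ by $h(z_0)$ and pass to a limit. We obtain a closed orbit in $\cL$ of period $a$, contrary to the choice of $a$. So $p$ is bounded and a subsequence converges.
\end{proof}

\begin{notation}
We write $E^r=\{\cA<r\}$. As $\cA$ vanishes on the zero section, $E^0$ is disjoint from it.
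\end{notation}

By (iii) the critical set is compact and the usual deformation lemma holds. We use it in the following form. Let $r<r'$ be regular values with at most one critical value between them, and let $U$ be an open set containing the critical points at that value. Then there is a homotopy $\Phi_s\colon E\to E$, starting at the identity and not increasing $\cA$, with
\begin{equation}\label{eq deformation}
\Phi_1(E^{r'}\setminus U)\subseteq E^r.
\end{equation}

\section{Cup Products and Degrees}\label{section estimates}

\subsection{Families of Loops}

Let $\cL$ again be a component of non-contractible loops. In this section cohomology is singular, with coefficients in any field.

\begin{definition}
Let $\Pi\colon W\to\cL$ be a continuous map. An \textbf{$\ell$-family} in $W$ is a map $g\colon Z\to W$ from a finite CW complex such that $\Pi\circ g$ is homotopic to a map whose values are $\ell$-Lipschitz loops.
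\end{definition}

Suppose that \eqref{eq finite} holds and that $\Pi$ is a Hurewicz fibration. For $V\subseteq E$ put $\widehat V=V\times_\cL W$, formed using $E\to B\overset{\iota}{\to}\cL$. Then $\widehat E$ is a fibration over $E$, and it is an oriented vector bundle of rank $nN$ over $B\times_\cL W$. Its Thom class restricts to a class
$$\theta\in H^{nN}(\widehat E,\widehat E^0).$$
We pull back classes from $W$ to $\widehat E$ without changing notation.

\begin{lemma}\label{lemma thom}
Let $g\colon Z\to W$ be an $\ell$-family and $\xi\in H^\bullet(W)$ a class with $g^*\xi\neq0$. Then $\theta\,\xi$ is non-zero in $H^\bullet(\widehat E^r,\widehat E^0)$ for all large $r$.
\end{lemma}

\begin{proof}
Let $(\gamma_z)_{z\in Z}$ be a family of $\ell$-Lipschitz loops homotopic to $\Pi\circ g$, and put $b(z)=(\gamma_z(i/N))_i$. The loop $\gamma_z$ and the broken geodesic through $b(z)$ are pointwise at distance at most $\delta$. So $b$ maps to $B$ and $\iota\circ b\simeq\Pi\circ g$. After a homotopy of $g$ we have $\iota\circ b=\Pi\circ g$, which gives a bundle map $b^*E\to\widehat E$. By Lemma \ref{lemma generating}(ii), on $b^*E$ we have
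$$\cA\leq-\tau(a'-\ell)\sum_i|p_i|+NC_0.$$
A large disc bundle $D\subseteq b^*E$ therefore gives a map $(D,\partial D)\to(\widehat E^r,\widehat E^0)$ for $r>NC_0$. It pulls $\theta\,\xi$ back to the product of the Thom class of $D$ with $g^*\xi$, which is non-zero.
\end{proof}

\subsection{Counting Periods}

\begin{theorem}\label{theorem cup}
Let $\Pi\colon W\to\cL$ be a continuous map, and let $\xi_1,\dots,\xi_k\in H^\bullet(W)$, $k\geq0$, be classes that vanish on the homotopy fibre of $\Pi$. Suppose that $g^*(\xi_1\cdots\xi_k)\neq0$ for some $\ell$-family $g$. Then the closed orbits in $\cL$ have at least $(k+1)/(2n+1)$ different periods in $(0,2\ell]$.
\end{theorem}

\begin{proof}
We may assume \eqref{eq finite}. Replacing $W$ by the mapping path space, we may also assume that $\Pi$ is a Hurewicz fibration. Let $c_1<\dots<c_s$ be the critical values of $\cA$. By Proposition \ref{proposition action}(i) it suffices to show $(2n+1)s>k$. Suppose that $(2n+1)s\leq k$, and choose numbers
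$$0=r_0<c_1<r_1<\dots<c_s<r_s.$$
We claim that $\omega_j=\theta\,\xi_1\cdots\xi_{(2n+1)j}$ vanishes on $(\widehat E^{r_j},\widehat E^0)$ for $0\leq j\leq s$. This is trivial for $j=0$. Assume it for $j-1$.

The set $\mathcal K$ of critical points at the level $c_j$ is compact, and $z_0$ embeds it into $T^*Q$. Take a triangulation of $T^*Q$. For a simplex $\Delta$, let $\mathrm{St}_\Delta$ be the open star of its barycentre in the barycentric subdivision. These stars cover $T^*Q$, and the stars of distinct simplices of equal dimension are disjoint. If the triangulation is fine enough, each set $\mathcal K\cap z_0^{-1}(\mathrm{St}_\Delta)$ lies in an open coordinate ball $D_\Delta\subseteq E$. Put
$$U_i=\bigcup_{\dim\Delta=i}D_\Delta\cap z_0^{-1}(\mathrm{St}_\Delta),\qquad i=0,\dots,2n.$$
These open sets cover $\mathcal K$. Each is a disjoint union of open subsets of balls, and over a ball $\widehat E$ is homotopy equivalent to the fibre of $\Pi$. Hence all the classes $\xi_1,\dots,\xi_k$ vanish on every $\widehat U_i$.

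Apply \eqref{eq deformation} with $r=r_{j-1}$, $r'=r_j$ and $U=\bigcup_iU_i$. The open set
$$V=E^{r_j}\cap\Phi_1^{-1}(E^{r_{j-1}})$$
contains $E^0$, and $V,U_0,\dots,U_{2n}$ cover $E^{r_j}$. Lift $\Phi_s$ to $\widehat E$. The lift deforms the pair $(\widehat V,\widehat E^0)$ into $(\widehat E^{r_{j-1}},\widehat E^0)$, so $\omega_{j-1}$ vanishes on $(\widehat V,\widehat E^0)$. On $\widehat E^{r_j}$ the class $\omega_{j-1}$ thus comes from a class relative to $\widehat V$. The remaining $2n+1$ factors of $\omega_j$ come from classes relative to $\widehat U_0,\dots,\widehat U_{2n}$ respectively. The product of these relative classes lies in $H^\bullet(\widehat E^{r_j},\widehat E^{r_j})=0$. This proves the claim.

There are no critical values above $r_s$. By \eqref{eq deformation} with $U=\emptyset$, the class $\omega_s$ vanishes on $(\widehat E^r,\widehat E^0)$ for every $r>r_s$. So does its multiple $\theta\,\xi_1\cdots\xi_k$, which contradicts Lemma \ref{lemma thom}.
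\end{proof}

Taking $W$ to be a point and $k=0$, we recover a familiar fact.

\begin{corollary}\label{corollary one}
If $\cL$ contains a loop of length at most $\ell$, then it contains a closed orbit of period at most $2\ell$.
\end{corollary}

\subsection{Counting Degrees}

\begin{theorem}\label{theorem degrees}
Let $\Pi\colon W\to\cL$ be a covering. Suppose that there are $k$ different degrees $d$ for each of which some $\ell$-family induces a non-zero map on $H^d(W)$. Then $\cL$ contains at least $k/(2n+1)$ closed orbits of period at most $2\ell$.
\end{theorem}

\begin{proof}
We may assume that there are finitely many such orbits. Then \eqref{eq finite} holds and the critical set of $\cA$ consists of finitely many circles. Let $\mu_1,\dots,\mu_s$ be their Morse indices.

Perturb $\cA$ to a Morse function by a $C^2$-small perturbation supported in a small compact neighbourhood of these circles. This leaves $E^0$ and Proposition \ref{proposition action}(iii) unchanged. By Proposition \ref{proposition action}(ii), every new critical point has its index in one of the intervals $[\mu_j,\mu_j+2n]$. Up to homotopy, $E$ is obtained from $E^0$ by attaching cells of these dimensions. The same is then true of the covering pair $(\widehat E,\widehat E^0)$.

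So $H^\bullet(\widehat E,\widehat E^0)$ is non-zero in at most $(2n+1)s$ degrees. By Lemma \ref{lemma thom} it is non-zero in the $k$ degrees $d+nN$.
\end{proof}

\section{Topology of the Loop Space Components}\label{section topology}

Fix $\eta\in\pi_1(Q,q_0)$ of infinite order in $H_1(Q;\Z)$ and a smooth based loop $\gamma$ representing it. For $m\geq1$ let $\cL_m\subseteq\cL Q$ be the component of $\gamma^m$.

\begin{definition}
We call $\eta$ \textbf{abundant} if for every starshaped $\Sigma\subseteq T^*Q$ there are $c,C>0$ such that, for all large $m$, the component $\cL_m$ contains at least $cm$ closed orbits of period at most $Cm$.
\end{definition}

\subsection{Rational Homotopy}

Consider the evaluation fibration $\cL_m\to Q$ with base point $\gamma^m$. For $k\geq2$, concatenation with $\gamma^m$ identifies $\pi_k(Q)=\pi_{k-1}(\Omega Q)$ with $\pi_{k-1}$ of the fibre. Up to sign, the connecting homomorphism is then $1-\eta^m$, where $\pi_1(Q)$ acts in the usual way. As in \cite{BH}, we obtain an injection
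\begin{equation}\label{eq coker}
\pi_k(Q)/(1-\eta^m)\pi_k(Q)\hookrightarrow\pi_{k-1}(\cL_m).
\end{equation}

The next lemma is a cohomological form of the argument behind the mapping theorem of \cite{FH}.

\begin{lemma}\label{lemma mapping}
Let $\Pi\colon W\to\cL_m$ be a based map. Assume one of the following:
\begin{enumerate}[(i)]
\item $W$ is a torus and $\Pi$ is injective on $\pi_1$;
\item $W$ is simply connected with rational homology of finite type, and $\Pi$ is injective on $\pi_j\otimes\Q$ for all $j\geq2$.
\end{enumerate}
Then every class of positive degree in $H^\bullet(W;\Q)$ vanishes on the homotopy fibre $F$ of $\Pi$.
\end{lemma}

\begin{proof}
In case (i) each component of $F$ maps trivially to $\pi_1(W)$. So $F\to W$ lifts to the contractible universal cover of $W$.

In case (ii) consider the fibre sequence $\Omega W\to\Omega\cL_m\to F\to W$. The action of $\Omega\cL_m$ on $F$ is transitive on components and commutes with the projection to $W$. It therefore suffices to treat the base component $F_0$. Since $\Omega W$ is connected, we have a fibre sequence of connected spaces
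$$\Omega W\longrightarrow\Omega_0\cL_m\longrightarrow F_0.$$
The rational homology of a connected loop space is the enveloping algebra of its rational homotopy Lie algebra \cite{MM}. By the Poincar\'e--Birkhoff--Witt theorem, the first map is thus injective in rational homology, and hence surjective in rational cohomology. By the Leray--Hirsch theorem, $H^\bullet(F_0;\Q)\to H^\bullet(\Omega_0\cL_m;\Q)$ is injective. The composite $\Omega_0\cL_m\to F_0\to W$ is constant, and the lemma follows.
\end{proof}

\begin{proposition}\label{proposition rational}
The class $\eta$ is abundant in each of the following cases.
\begin{enumerate}[(i)]
\item For some odd $k\geq3$, the map $1-\eta$ is not surjective on $\pi_k(Q)\otimes\Q$.
\item For some even $k\geq2$ there is $\alpha\in\pi_k(Q)$ such that, for every $m$, the elements $\alpha,\eta\alpha,\dots,\eta^{m-1}\alpha$ are linearly independent in the cokernel of $1-\eta^m$ on $\pi_k(Q)\otimes\Q$.
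\end{enumerate}
In both cases the $cm$ orbits in $\cL_m$ can be chosen with different periods.
\end{proposition}

\begin{proof}
Let $e\colon S^{k-1}\to\Omega S^k$ be a based map that generates $\pi_{k-1}$ and whose values are uniformly Lipschitz loops.

(i) Choose a smooth based map $\alpha\colon S^k\to Q$ whose rational class is not in the image of $1-\eta$. Since $1-\eta$ divides $1-\eta^m$, it is not in the image of $1-\eta^m$ either. Put
$$\Pi\colon W=\Omega S^k\longrightarrow\cL_m,\qquad\Pi(w)=(\alpha\circ w)*\gamma^m.$$
As $k$ is odd, the rational homotopy of $W$ is one-dimensional and lies in degree $k-1$. By \eqref{eq coker} and Lemma \ref{lemma mapping}, a generator $\xi\in H^{k-1}(W;\Q)$ vanishes on the homotopy fibre of $\Pi$. Define
$$g\colon(S^{k-1})^m\longrightarrow W,\qquad g(x_1,\dots,x_m)=e(x_1)*\dots*e(x_m).$$
Then $g^*\xi=\xi_1+\dots+\xi_m$, where $\xi_i$ is a generator in degree $k-1$ of the $i$-th sphere. These classes have even degree, so
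$$g^*(\xi^m)=m!\,\xi_1\cdots\xi_m\neq0.$$
The loop $\Pi(g(x))$ consists of $2m$ uniformly Lipschitz pieces. Giving each piece the time $1/(2m)$ shows that $g$ is a $Cm$-family, with $C$ independent of $m$. By Theorem \ref{theorem cup} there are at least $m/(2n+1)$ periods in $(0,2Cm]$.

(ii) Represent $\alpha$ by a smooth map and put
$$\Pi\colon W=(S^{k-1})^m\longrightarrow\cL_m,\qquad
\Pi(x)=(\alpha\circ e(x_1))*\gamma*\dots*(\alpha\circ e(x_m))*\gamma.$$
The spheres have odd dimension, so they form a basis of the rational homotopy of $W$. Under \eqref{eq coker} the $i$-th sphere represents $\eta^{i-1}\alpha$. Hence Lemma \ref{lemma mapping} applies, in its case (i) if $k=2$ and in its case (ii) otherwise. The identity of $W$ is a $Cm$-family as before. Apply Theorem \ref{theorem cup} to $\xi_1,\dots,\xi_m$.
\end{proof}

\subsection{Twisted Loop Spaces Modulo a Prime}

Let $X$ be the universal cover of $Q$ with the lifted metric, and let $t$ be the deck transformation given by $\eta$. The \textbf{twisted loop space}
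$$W_m=\{c\colon[0,1]\to X\mid c(1)=t^mc(0)\}$$
is a covering space of $\cL_m$. From now on $p$ denotes a prime and $\Z_{(p)}$ the integers localised at $p$. In this subsection we assume:
\begin{equation}\label{eq local}
H_\bullet(X;\Z_{(p)})\text{ is a finitely generated $\Z_{(p)}$-module.}
\end{equation}
A \textbf{$p$-equivalence} is a map between simply connected spaces that induces an isomorphism on $\Z_{(p)}$-homology. It also induces isomorphisms on the $\F_p$-homology of the based and of the free loop spaces.

\begin{lemma}\label{lemma finite model}
There are finite simply connected simplicial complexes $Y$, $Y'$, Lipschitz $p$-equivalences $u\colon Y\to X$ and $u'\colon Y'\to X$, and maps $j_0,j_1\colon Y\to Y'$ with $u'j_0=u$ and $u'j_1=tu$.
\end{lemma}

\begin{proof}
We first show that any map $Y_0\to X$ from a finite simply connected complex extends to a $p$-equivalence on a finite simply connected complex. By \eqref{eq local} the relative $\Z_{(p)}$-homology is finitely generated. By the $p$-local relative Hurewicz theorem, its lowest non-zero group is generated by finitely many relative homotopy classes of degree at least two. Attaching cells along them kills that group. Continue in this way up to the degree $k=\max\{n,\dim Y_0\}$. We obtain a complex $Y_1$ of dimension at most $k$ whose only relative homology group is
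$$H_{k+1}(X,Y_1;\Z_{(p)})\subseteq H_k(Y_1;\Z_{(p)}).$$
This module is free. Attaching $(k+1)$-cells along a basis gives a $p$-equivalence. By relative simplicial approximation, all complexes and maps can be taken piecewise linear, for a triangulation of $X$ lifted from a smooth triangulation of $Q$.

Starting from a point we get $u\colon Y\to X$. Starting from two copies of $Y$ joined by an edge, mapped by $u$ and $tu$, we get $u'\colon Y'\to X$.
\end{proof}

The following lemma adapts Gromov's estimate \cite{Gro}. The point is that the constant does not depend on $m$.

\begin{lemma}\label{lemma gromov}
There is $C>0$ such that for all $m\geq1$ and $d\geq0$, every class in $H_d(W_m;\F_p)$ lies in the image of a $C(m+d)$-family.
\end{lemma}

\begin{proof}
Let $P_m$ be the space of tuples $(y_i,\beta_i)_{i\in\Z/m}$, where $y_i\in Y$ and $\beta_i$ is a path in $Y'$ from $j_0(y_i)$ to $j_1(y_{i+1})$. Concatenating the paths $t^iu'\beta_i$ for $i=0,\dots,m-1$ defines a map $P_m\to W_m$.

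Cutting paths into $m$ pieces identifies $W_m$ with the space of tuples $(x_i,c_i)_{i\in\Z/m}$, where $c_i$ is a path in $X$ from $x_i$ to $tx_{i+1}$. So $P_m\to W_m$ is a map of fibrations over the $p$-equivalence $Y^m\to X^m$. On the fibres it is equivalent to $(\Omega Y')^m\to(\Omega X)^m$. By the Serre spectral sequence it is an isomorphism on $\F_p$-homology. Hence a class in $H_d(W_m;\F_p)$ comes from a map $Z\to P_m$, where $Z$ is a finite complex of dimension at most $d$. We deform the paths $\beta_i(z)$ in three steps, keeping their endpoints fixed.

\emph{Step 1: polygons.} Let $x,x'\in Y'$ be nearby points with barycentric coordinates $x_\nu,x'_\nu$. Following Milnor \cite{Mil}, let $\mu(x,x')$ be the point whose coordinates are proportional to $\min\{x_\nu,x'_\nu\}$. It depends continuously on $(x,x')$, it shares a simplex with $x$ and one with $x'$, and $\mu(x,x)=x$. Subdivide $[0,1]$ finely, and replace each short arc from $x$ to $x'$ by the two segments through $\mu(x,x')$. After this homotopy each $\beta_i(z)$ is a polygon with a fixed number $M$ of sides. Every side is a segment in a simplex, and the corners depend continuously on $z$.

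\emph{Step 2: few sides leave the $1$-skeleton.} The interior corners of all $m$ polygons define a map $Z\to(Y')^{m(M-1)}$. Push it off the product cells of dimension greater than $d$, one cell at a time, as in the proof of the cellular approximation theorem. Each corner stays in the smallest closed simplex that contained it, so every side remains a segment in a simplex. Afterwards, for each $z$, at most $d$ interior corners are not vertices of $Y'$. Hence at most $2d+2m$ sides are not contained in the $1$-skeleton.

\emph{Step 3: collapsing.} As $Y'$ is simply connected, there is a piecewise linear homotopy from the identity to a map $\kappa\colon Y'\to Y'$ that is constant on an open neighbourhood $O$ of the $1$-skeleton. Replace $\beta_i$ by $\kappa\circ\beta_i$, joined to the old endpoints by the two tracks of this homotopy.

The resulting element of $W_m$ consists of the images of $mM$ sides and $2m$ tracks. Each of these pieces is $C_1$-Lipschitz when run in unit time, where $C_1$ depends only on $u'$ and the homotopy, because $t$ is an isometry. Give each side a weight $w\in[0,1]$ that depends continuously on the side, equals $0$ if the side lies in the $1$-skeleton, and equals $1$ if it leaves $O$. Give each track the weight $1$. All pieces with $w<1$ are constant.

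Now run each piece in a time proportional to $w+1/(mM)$. The sum of these numbers is at most $2d+4m+3$. This reparametrisation is continuous in $z$ and makes every path $C_1(2d+4m+3)$-Lipschitz.
\end{proof}

Next we remove the twist. Related comparisons of twisted and untwisted loop spaces modulo $p$ occur in the study of finite groups of Lie type, see \cite{GL}.

\begin{lemma}\label{lemma untwist}
There is $k\geq1$ such that $H_\bullet(W_m;\F_p)\cong H_\bullet(\cL Y;\F_p)$, as graded vector spaces, for all positive multiples $m$ of $k$.
\end{lemma}

\begin{proof}
Let $\phi\colon X\to X$ be a based map freely homotopic to $t$. Then $W_m$ is homotopy equivalent to the space of paths $c$ with $c(1)=\phi^m(c(0))$. This space is weakly equivalent to the cyclic bar construction of the Moore loop monoid $\Omega X$ with coefficients in $\Omega X$, where one of the two actions is twisted by $\phi^m$; see \cite{Goo} and, for the twisted case, \cite[Appendix A]{CP}. Let $R=C_\bullet(\Omega X;\F_p)$. Taking chains identifies the homology of $W_m$ with Hochschild homology:
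$$H_\bullet(W_m;\F_p)\cong HH_\bullet(R;R_{\phi^m}),\qquad H_\bullet(\cL X;\F_p)\cong HH_\bullet(R;R).$$

The complex $Y$ is finite and simply connected. By Adams--Hilton \cite{AH} there is a quasi-isomorphism of differential graded algebras $A\to C_\bullet(\Omega Y;\F_p)$, where $A$ is a tensor algebra on finitely many generators of positive degree. Composing with $\Omega u$ gives a quasi-isomorphism $\rho\colon A\to R$.

Since $A$ is cofibrant, any quasi-isomorphism of differential graded algebras induces a bijection on homotopy classes of algebra maps out of $A$, see \cite{FHT}. Thus $[A,R]\cong[A,A]$. This set is \emph{finite}, because $A$ has finitely many generators and is a finite set in each degree. Composition with the quasi-isomorphism $\phi_*\colon R\to R$ permutes $[A,R]$. Let $k$ be the order of this permutation. Then $\phi_*^m\rho\simeq\rho$ whenever $k$ divides $m$.

For an algebra map $\rho'\colon A\to R$, let $R(\rho,\rho')$ denote $R$ with $A$ acting through $\rho$ on one side and through $\rho'$ on the other. A homotopy from $\rho$ to $\rho'$ is an algebra map from $A$ to the path algebra $R^I$ of $R$. Let $A$ act on $R^I$ through the constant homotopy at $\rho$ on one side and through the given homotopy on the other. The two end point maps are then quasi-isomorphisms of bimodules
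$$R(\rho,\rho)\longleftarrow R^I\longrightarrow R(\rho,\rho').$$
Hochschild homology over a field is invariant under quasi-isomorphisms of the algebra and of the bimodule. For $k\mid m$ we conclude that
$$HH_\bullet(R;R_{\phi^m})\cong HH_\bullet\big(A;R(\rho,\phi^m_*\rho)\big)\cong HH_\bullet\big(A;R(\rho,\rho)\big)\cong HH_\bullet(R;R).$$
Finally, $H_\bullet(\cL X;\F_p)\cong H_\bullet(\cL Y;\F_p)$ since $u$ is a $p$-equivalence.
\end{proof}

\begin{proposition}\label{proposition modular}
If \eqref{eq local} holds for some prime $p$ and $X$ is not rationally acyclic, then some power of $\eta$ is abundant.
\end{proposition}

\begin{proof}
We recall Sullivan's argument, see \cite{VS}. The rational cohomology of $Y$ is that of $X$, so it is finite-dimensional and non-trivial. The minimal model $\Lambda V$ of $Y$ therefore has a generator of odd degree. Let $y$ be one of lowest degree, and let $x_1,\dots,x_r$ be the generators of smaller degree. The $x_i$ are even and closed, and $dy$ is a polynomial in them.

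The model of $\cL Y$ is $\Lambda(V\oplus\bar V)$ with $d\bar v=-s(dv)$, where $s$ is the derivation of degree $-1$ with $sv=\bar v$ and $s\bar v=0$. The $\bar x_i$ are odd and closed, and $d\bar y$ lies in the ideal they generate. Hence $\bar x_1\cdots\bar x_r\,\bar y^{\,j}$ is a cocycle for every $j$. It restricts to a non-zero class in $H^\bullet(\Omega Y;\Q)=\Lambda\bar V$. So $H_d(\cL Y;\Q)\neq0$ for all $d$ in an infinite arithmetic progression. The integral homology of $\cL Y$ is finitely generated in each degree, so $H_d(\cL Y;\F_p)\neq0$ for the same $d$.

Let $k$ be as in Lemma \ref{lemma untwist} and let $m$ be a large multiple of $k$. Then $H_d(W_m;\F_p)\neq0$ for at least $cm$ degrees $d\leq m$, with $c>0$ independent of $m$. By Lemma \ref{lemma gromov}, in each of these degrees some $2Cm$-family is non-zero on homology, and hence on cohomology. Theorem \ref{theorem degrees} gives at least $cm/(2n+1)$ closed orbits in $\cL_m$ of period at most $4Cm$. Thus $\eta^k$ is abundant.
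\end{proof}

\section{Main Theorem}\label{section main}

\subsection{Counting Simple Orbits and Examples}

The restriction to prime multiples in the next proof goes back to \cite{BH}.

\begin{proposition}\label{proposition count}
If $\pi_1(Q)$ contains an abundant element, then \eqref{eq main} holds for every starshaped $\Sigma\subseteq T^*Q$.
\end{proposition}

\begin{proof}
We may assume that $\cN_\Sigma(T)$ is finite for all $T$. Let $\eta$ be abundant, with constants $c,C$ valid for $m\geq m_0$. Choose a homomorphism $\chi\colon\pi_1(Q)\to\Z$ with $e=\chi(\eta)>0$, and increase $m_0$ so that $m_0>e$. We call the value of $\chi$ on a closed orbit its winding number. All orbits in $\cL_m$ have the winding number $em\neq0$. So different closed orbits in $\cL_m$ have different underlying simple orbits.

Let $m\geq m_0$ be prime. A closed orbit in $\cL_m$ of period at most $Cm$ is the $r$-th iterate of a simple orbit, where $r$ divides $em$. If $m$ divides $r$, the simple orbit has period at most $C$. This happens for at most $\cN_\Sigma(C)$ of the orbits. Otherwise $r$ divides $e$, and the simple orbit has the winding number $m\cdot(e/r)$. The largest prime factor of this number is $m$, so different primes give different simple orbits. Therefore
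$$\cN_\Sigma(T)\geq\sum_{\substack{m_0\leq m\leq T/C\\ m\text{ prime}}}\big(cm-\cN_\Sigma(C)\big)
=\Big(\frac{c}{2C^2}+o(1)\Big)\frac{T^2}{\log T}$$
by the prime number theorem. This is the first inequality.

The number of all closed orbits of period at most $T$ is $\sum_{r\geq1}\cN_\Sigma(T/r)$. Counting those in $\cL_m$ for all integers $m_0\leq m\leq T/C$ gives
$$\sum_{r\geq1}\cN_\Sigma(T/r)\geq\Big(\frac{c}{2C^2}+o(1)\Big)T^2.$$
Suppose that $\cN_\Sigma(T)\leq\varepsilon T^2$ for all $T\geq T_0$, and let $T_{\min}$ be the smallest period. Only the terms with $r\leq T/T_{\min}$ are non-zero, so the left-hand side is at most
$$\frac{\pi^2}{6}\,\varepsilon T^2+\cN_\Sigma(T_0)\frac{T}{T_{\min}}.$$
Hence $\varepsilon\geq3c/(\pi^2C^2)$, which is the second inequality.
\end{proof}

\begin{theorem}\label{theorem criteria}
Let $Q$ be a closed connected manifold of dimension $n\geq2$ with universal cover $X$, and let $\eta\in\pi_1(Q)$ have infinite order in $H_1(Q;\Z)$. Then \eqref{eq main} holds for every starshaped $\Sigma\subseteq T^*Q$ in each of the following cases:
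\begin{enumerate}[(i)]
\item $1-\eta$ is not surjective on $\pi_k(Q)\otimes\Q$ for some odd $k\geq3$;
\item $X$ is not rationally acyclic, and $H_\bullet(X;\Z_{(p)})$ is finitely generated for some prime $p$;
\item $\pi_1(Q)\cong\Z$.
\end{enumerate}
\end{theorem}

Before the proof, we give three examples.
\begin{enumerate}[1)]
\item Case (ii) contains every bundle with simply connected closed fibre of positive dimension over a closed aspherical manifold with non-zero first Betti number.
\item For $(S^1\times S^3)\,\#\,\mathbb{CP}^2$ the group $H_2(X;\Q)$ is infinite-dimensional. Here Proposition \ref{proposition rational}(ii) applies with $k=2$.
\item Compose the diffeomorphisms $(x,y)\mapsto(xy,y)$ and $(x,y)\mapsto(x,yx)$ of $S^3\times S^3$, and let $Q$ be the mapping torus. A generator $\eta$ acts on $\pi_3(Q)=\Z^2$ by a hyperbolic matrix. So for all $m\geq1$ the map $1-\eta^m$ is invertible on all higher rational homotopy groups, and $\cL_m$ has the rational homology of a circle. Here the orbits come from Proposition \ref{proposition modular}.
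\end{enumerate}

\subsection{Proof of the Main Theorem}

We may always replace $Q$ by a finite connected cover. Indeed, let $\Sigma'$ be the lift of $\Sigma$ to a cover of degree $d$. A simple orbit on $\Sigma'$ of period at most $T$ lies over a simple orbit on $\Sigma$ of period at most $T$, and at most $d$ of them lie over the same one. Thus $\cN_\Sigma\geq\cN_{\Sigma'}/d$.

\begin{proof}[Proof of Theorem \ref{theorem criteria}]
Cases (i) and (ii) follow from Propositions \ref{proposition rational}, \ref{proposition modular} and \ref{proposition count}. In case (iii) we may assume that $Q$ is orientable and that $\eta$ is a generator. As $Q$ is compact and $\Z[t^{\pm1}]$ is Noetherian, $H_\bullet(X;\Z)$ is a finitely generated $\Z[t^{\pm1}]$-module.

Suppose first that $H_\bullet(X;\Q)$ is finite-dimensional. Then $H_\bullet(X;\Z)$ is annihilated by a non-zero polynomial $P\in\Z[t]$. Let $p$ be a prime dividing none of its non-zero coefficients. Then $\Z_{(p)}[t^{\pm1}]/(P)$ is a finitely generated $\Z_{(p)}$-module, and hence so is $H_\bullet(X;\Z_{(p)})$. In the Wang sequence
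$$H_n(X;\Q)\longrightarrow H_n(Q;\Q)\longrightarrow H_{n-1}(X;\Q)$$
the middle term is non-zero. Since $n\geq2$, the space $X$ is not rationally acyclic. So case (ii) applies.

Otherwise, let $k\geq2$ be minimal such that $H_k(X;\Q)$ is infinite-dimensional. We apply the Hurewicz theorem modulo the Serre class of abelian groups of finite rational rank \cite{Ser}. It shows that the $\Q[t^{\pm1}]$-linear map
$$\pi_k(Q)\otimes\Q=\pi_k(X)\otimes\Q\longrightarrow H_k(X;\Q)$$
has a finite-dimensional cokernel. Its image is thus an infinite-dimensional, finitely generated module over the principal ideal domain $\Q[t^{\pm1}]$, and so has a free summand. We obtain a surjection of modules
$$\pi_k(Q)\otimes\Q\longrightarrow\Q[t^{\pm1}],$$
where $\eta$ acts on the target as $t$. If $k$ is odd, case (i) applies, because $1-t$ is not surjective on the target. If $k$ is even, choose $\alpha\in\pi_k(Q)$ that maps to a non-zero constant. The elements $1,t,\dots,t^{m-1}$ are linearly independent modulo $1-t^m$. So Proposition \ref{proposition rational}(ii) applies, and Proposition \ref{proposition count} finishes the proof.
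\end{proof}

\begin{proof}[Proof of the Main Theorem]
(b) Let $\eta$ be the class of the orbit through $q_0$. Sending a point to its orbit is a section of the evaluation map $\cL_1\to Q$. The connecting homomorphisms of this fibration therefore vanish, so $1-\eta=0$ on $\pi_k(Q)$ for all $k\geq2$. By Theorem \ref{theorem criteria}(i) it remains to find a non-zero rational homotopy group of $X$ in odd degree.

Suppose that there is none. Inductively, each rational Postnikov stage of $X$ is a product of Eilenberg--MacLane spaces of even degree. Indeed, such a product has no cohomology in odd degrees, so the next $k$-invariant vanishes. By assumption at least one factor is non-trivial. Then $X$ has rational homology in arbitrarily high degrees, which is impossible for an $n$-manifold.

(c) We may assume $\pi_1(Q)=\Z\times K$. Let $\chi$ be the projection to $\Z$. The elements $(m,x)$, with $x\in K$ of word length at most $m$, lie in at least $cm$ conjugacy classes and are represented by loops of length $O(m)$. By Corollary \ref{corollary one} there are at least $cm$ closed orbits with winding number $m$ and period at most $Cm$. This is all that the proof of Proposition \ref{proposition count} uses, now with $e=1$.

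(a) Suppose first that $\pi_1(Q)$ is not virtually nilpotent. After passing to a finite cover, it is either solvable, or linear and not virtually solvable. Then the number of conjugacy classes meeting the ball of radius $j$ grows exponentially in $j$, by \cite{BC} and \cite{BCLM} respectively. By Corollary \ref{corollary one} the number of closed orbits of period at most $T$ grows exponentially. This number is at most $\cN_\Sigma(T)\cdot T/T_{\min}$, so $\cN_\Sigma$ grows exponentially too, as in \cite{Hei}.

If $\pi_1(Q)$ is virtually nilpotent, we may assume that it is nilpotent and torsion-free. Being infinite, it is then isomorphic to $\Z$ or surjects onto $\Z^2$. The first case is Theorem \ref{theorem criteria}(iii). In the second case, Corollary \ref{corollary one} gives for each primitive vector $w\in\Z^2$ a closed orbit of period $O(|w|)$ that maps to $w$. These orbits are simple and distinct, so $\cN_\Sigma(T)\geq cT^2$ for large $T$.
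\end{proof}

As in \cite{Pel}, the proof of (b) uses the action only through the section of the evaluation map. We end with a qualitative consequence. For Finsler metrics the same deduction appears in \cite{DX}.

\begin{corollary}\label{corollary rf}
Let $Q$ be a closed connected manifold of dimension at least two whose fundamental group is infinite and residually finite. Then every starshaped hypersurface in $T^*Q$ carries infinitely many geometrically distinct closed Reeb orbits.
\end{corollary}

\begin{proof}
Suppose that there are only finitely many. By Corollary \ref{corollary one}, the group $\pi_1(Q)$ is covered by the conjugates of finitely many cyclic subgroups. An infinite, finitely presented, residually finite group with this property is cyclic or dihedral \cite{BCEL}. This contradicts part (a) of the Main Theorem.
\end{proof}

\end{document}
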